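\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[round,authoryear]{natbib}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Random row-permutation matrices: The exact singularity probability and its applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study matrices whose rows are independent uniformly random permutations of a fixed vector of $n$ distinct integers of size $O(n)$. For every $p\ge2$ up to the dimension spanned by all the permutations, we prove that $p$ rows are linearly dependent with probability $(1+O(n^{-1+\varepsilon}))\,\tau\binom p2/n!$. Here $\tau=2$ if the set of entries is symmetric about zero, and $\tau=1$ otherwise. Thus singularity comes asymptotically from two equal or opposite rows. For square matrices the previous bound was polynomial in $1/n$ [arXiv:2512.21779], and its authors suggested that an exponential or smaller bound should hold. As applications, we find the singularity probability of Spearman's rank correlation matrix for all $2\le p\le n-1$, and the asymptotic number of singular row-Latin squares.
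\end{abstract}

\section{Introduction}

Invertibility is one of the most basic properties of a random matrix. The log-determinant of a correlation matrix, its inverse, and the least squares estimator for a random design are defined only when the matrix involved has full rank. For entries with a joint density this holds almost surely. For discrete entries it can fail, and the guiding conjecture is that it fails mostly for the simplest available reason, such as two equal rows.

For $n\times n$ matrices with independent uniform signs, this conjecture has a long history. \citet{Kom} proved that the singularity probability tends to zero. \citet{KKS} obtained an exponential bound, which was improved by \citet{TV} and \citet{BVW}. \citet{Tik} found the rate $(1/2+o(1))^n$. \citet{JSS} obtained exact asymptotics for non-uniform distributions on a fixed finite set. Recently \citet{HSW} settled the uniform case, including the formula $(2+o(1))n^22^{-n}$ for signs. In these sharp results the entries are independent and take a fixed number of values. For independent entries uniform on $\{-m,\ldots,m\}$ with $m$ growing, \citet{KL} proved the bound $m^{-cn}$.

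Rank statistics lead to matrices with neither property. The ranks of $n$ independent observations of a continuous variable form a uniform permutation of $1,\ldots,n$. Spearman's matrix of independent variables is therefore the Gram matrix of independently permuted copies of one vector, which is the starting point of its spectral theory \citep{BZ,BLPZ}. A matrix with such rows is called a \emph{row-permutation matrix}. When the permuted vector has $n/2$ zeros and $n/2$ ones, its singularity was studied by \citet{Ng}, \citet{FJLS} and \citet{Tran}, and \citet{JSS} found the exponential rate. \citet{Jiang} determined the probability that random permutation matrices, regarded as vectors of length $n^2$, fail to form a basis of the space spanned by all of them.

Much less is known when the permuted vector takes many values. Under mild assumptions on that vector, \citet{DNPTV} proved a bound on the singularity probability which is polynomial in $1/n$. They suggested that it could be strengthened to an exponential bound, or to a still smaller one when the entries have small multiplicities. For distinct entries the obvious lower bound, coming from two equal rows, is about $\binom n2/n!$.

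In this paper we show that equal or opposite rows give the exact asymptotics for all vectors of distinct integers of size $O(n)$. This class includes $(1,\ldots,n)$ and the centered ranks. The main task is to rule out hyperplanes containing many permutations. Their probability weights range from about $1/n$ down to about $1/n!$, so an error term $e^{-Mn}$ is too large for every fixed $M$.

We follow the normal vector of such a hyperplane modulo increasing powers of a fixed prime. We stop when the proportion of permutations orthogonal to it first jumps above the expected value, and we count the possible stopping points by treating them as random. This is a modular form of the threshold and inversion of randomness arguments of \citet{Tik}. The jumps are estimated by a Fourier moment of order proportional to $n/\log n$. Moments of this order, and their use to reach a precision of $n^{1+\varepsilon}$ times the probability of a single row, are due to \citet{HSW} in the setting of independent entries. The additional step here is to condition on a coarser residue before taking the moment. This bounds the number of permutations involved without destroying the cancellation. What remains is a problem about a matrix with few rows, which we handle one column at a time.

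The contributions of the paper are the following.
\begin{enumerate}
\item We show that the rows of a square row-permutation matrix lie in a hyperplane containing at least $n^{1+\varepsilon}$ permutations with probability at most $n^{-n}e^{o(n)}$.
\item We determine the probability of linear dependence up to a factor $1+O(n^{-1+\varepsilon})$, uniformly in the number of rows. For the vectors considered here, this answers the question of \citet{DNPTV} with an asymptotic formula.
\item We deduce the corresponding formulas for Spearman's matrix, for row-Latin squares, and for almost every real vector.
\end{enumerate}

Section 2 fixes the notation and collects some facts on integer matrices. Section 3 states the main results, Section 4 gives the applications, and Section 5 discusses the scope of the results. The proofs are in Section 6, and two anti-concentration lemmas are proved in the Appendix.

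\section{Preliminary results on integer matrices}

Fix $\Lambda\ge1$ and $\varepsilon\in(0,1)$. Throughout, $a=(a_1,\ldots,a_n)$ satisfies
\begin{equation}\label{eq:a}
a_1,\ldots,a_n\ \text{are distinct integers},\qquad \max_i|a_i|\le\Lambda n .
\end{equation}
We assume that $n$ is large in terms of the fixed parameters. All estimates are uniform in $a$. Let $A=\{a_1,\ldots,a_n\}$, and let $\Omega$ be the set of the $N=n!$ rearrangements of $a$. Let $X,X_0,X_1,\ldots$ be independent and uniform on $\Omega$. The $i$th entry of a vector $x\in\Omega$ is $x(i)$. With $\sigma=\sum_ia_i$, put
\[
d=\dim\spn\Omega=\begin{cases}n,&\sigma\ne0,\\ n-1,&\sigma=0,\end{cases}
\qquad
\tau=\begin{cases}2,&A=-A,\\1,&A\ne-A.\end{cases}
\]
We write $[j]=\{1,\ldots,j\}$ and $e(z)=\exp(2\pi\mathrm{i}z)$, and $\|z\|$ is the distance from $z\in\R$ to $\Z$.

\medskip\noindent\textbf{Coordinates.}
For $x\in\Omega$ define $\bar x\in\Z^d$ by
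\[
\bar x=(x(1),\ldots,x(n-1),1)\ \text{ if }\sigma\neq0,\qquad
\bar x=(x(1),\ldots,x(n-1))\ \text{ if }\sigma=0 .
\]
Since $x(n)=\sigma-\sum_{i<n}x(i)$, there is an injective linear map $\Z^d\to\Z^n$ taking each $\bar x$ to $x$. So the vectors $x$ and the vectors $\bar x$ satisfy the same linear relations. Moreover, a congruence $\sum_i\theta_i\bar x_i\equiv c\pmod Q$ in $\Z^d$ implies a congruence $\sum_i\theta_ix_i\equiv c'\pmod Q$ in $\Z^n$, where $c'$ depends only on $c$.

\medskip\noindent\textbf{Subspaces and circuits.}
A vector in a $j$-dimensional subspace $V$ is determined by $j$ suitable coordinates. Hence, as in \citet{Od},
\begin{equation}\label{eq:odl}
|\Omega\cap V|\le n^j .
\end{equation}
A \emph{circuit} is a minimal linearly dependent family. All points of $\Omega$ have the same nonzero norm, so a circuit in $\Omega$ has size at least two, and those of size two are the equal or opposite pairs.

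By Hadamard's inequality, a $j\times j$ matrix with $j\le n$ and entries bounded by $\Lambda n$ has determinant at most $n^{2j}$ in absolute value. By Cramer's rule, a circuit of size $c\le n$ therefore satisfies an integer relation whose coefficients are nonzero and bounded by $n^{2c}$. Their product has at most $n^2$ prime factors that are at least $n^2$, while $[n^2,n^3]$ contains more than $n^2$ primes. This gives the following fact.
\begin{quote}
(C) Every circuit of size at most $n$ satisfies a linear relation modulo some prime $Q\in[n^2,n^3]$ in which all coefficients are nonzero modulo $Q$.
\end{quote}

\noindent\textbf{Smith normal form.}
Fix a prime $\ell\ge16\Lambda$. For a linearly independent tuple $y=(y_1,\ldots,y_j)\in\Omega^j$, let $V(y)$ be its span. Let $D(y)$ be the largest power of $\ell$ dividing the product of the invariant factors of the matrix with rows $\bar y_i$. This product divides every $j\times j$ minor, so $D(y)\le n^{2j}$. If $Q$ is a power of $\ell$ and $u$ is uniform on $(\Z/Q\Z)^d$, the Smith normal form gives
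\begin{gather}
\#\Big\{\theta\in(\Z/Q\Z)^j:\sum_i\theta_i\bar y_i\equiv0\Big\}\le D(y),\label{eq:smith1}\\
\P\big(\ip{\bar y_i}{u}\equiv0\text{ for all }i\big)\le D(y)\,Q^{-j}.\label{eq:smith2}
\end{gather}

\noindent\textbf{Sums of independent variables.}
We quote two results. By \citet{dB}, no antichain in a product of finite chains is larger than the largest rank level. By \citet{MR}, for $m\ge2$ and $g\ge3$, a sum of $g$ independent uniform variables on $[m]$ has all atoms at most $\sqrt{6/(\pi(m^2-1)g)}$.

Let $\xi_1,\ldots,\xi_{2s}$ be independent and uniform on a set of $m\ge2$ real numbers, with $s\ge2$. The solutions of $\xi_1+\cdots+\xi_s=\xi_{s+1}+\cdots+\xi_{2s}$ form an antichain once the order is reversed in the last $s$ coordinates. Since $m^2-1\ge3m^2/4$, it follows that
\begin{equation}\label{eq:LO}
\P(\xi_1+\cdots+\xi_s=\xi_{s+1}+\cdots+\xi_{2s})\le\frac{2}{m\sqrt{\pi s}} .
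\end{equation}

\section{Main result}

\subsection{Subspaces containing many permutations}

Call a proper subspace of $\spn\Omega$ \emph{rich} if it contains at least $n^{1+\varepsilon}$ points of $\Omega$.

\begin{thm}\label{thm:rich}
Under \eqref{eq:a},
\begin{equation}\label{eq:rich}
\P(X_1,\ldots,X_d\text{ lie in a common rich subspace})\le n^{-n}e^{o(n)} .
\end{equation}
Consequently,
\begin{equation}\label{eq:span}
\E\,\big|\Omega\cap\spn(X_1,\ldots,X_{d-1})\big|\le n^{1+\varepsilon}+o(1).
\end{equation}
\end{thm}

\begin{remark}
Both exponents in \eqref{eq:rich} are best possible. If $\sigma\ne0$, the points with $x(1)=a_1$ lie in a rich hyperplane, which contains all the rows with probability $n^{-n}$. Also, with probability $(1-o(1))/n!$ the first two rows coincide and there are no other coincidences. The rows then span a proper subspace containing at least $n-2$ points. Since $1/n!=n^{-n}e^{n+o(n)}$, the threshold $n^{1+\varepsilon}$ cannot be lowered to $n-2$.
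\end{remark}

\subsection{The singularity probability}

\begin{thm}\label{thm:main}
Under \eqref{eq:a}, uniformly for $2\le p\le d$,
\[
\P(X_1,\ldots,X_p\text{ are linearly dependent})
=\frac{\tau}{n!}\binom p2\Big(1+O(n^{-1+\varepsilon})\Big).
\]
Conditionally on dependence, two of the rows are equal or opposite with probability $1-O(n^{-1+\varepsilon})$. The implied constants depend only on $\Lambda$ and $\varepsilon$.
\end{thm}

For $p>d$ the rows are always dependent, so the theorem covers the whole nontrivial range.

\begin{remark}
For independent signs, rows and columns contribute equally to the singularity probability. Here the columns do not contribute. A row takes $n!$ equally likely values, whereas a column of the square matrix has independent entries and takes $n^n$ equally likely values. The proof uses this gap of $e^{n+o(n)}$ to dispose of almost constant normal vectors.
\end{remark}

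\section{Application}

Consider $n$ independent and identically distributed observations of $p$ independent continuous variables. Let $R_{ij}$ be the rank of observation $i$ for variable $j$. Spearman's rank correlation matrix is the $p\times p$ matrix
\[
\boldsymbol\rho=\frac{3}{n(n^2-1)}\,SS^\top,\qquad S_{ji}=2R_{ij}-n-1 .
\]
The rows of $S$ are independent uniform rearrangements of $a=(2i-n-1)_{i\le n}$. For this vector $d=n-1$ and $\tau=2$, and Theorem \ref{thm:main} gives the following.

\begin{cor}
Uniformly for $2\le p\le n-1$,
\[
\P(\det\boldsymbol\rho=0)=\frac{p(p-1)}{n!}\Big(1+O(n^{-1+\varepsilon})\Big).
\]
Given that $\boldsymbol\rho$ is singular, it has an off-diagonal entry equal to $\pm1$ with probability $1-O(n^{-1+\varepsilon})$.
\end{cor}

This is the probability, under independence, that the statistics $\log\det\boldsymbol\rho$ and $\boldsymbol\rho^{-1}$ are undefined. It is also the probability that a linear model with intercept is not estimable on a random Latin hypercube design with $n$ runs, $p$ factors and equally spaced levels.

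A \emph{row-Latin square} of order $n$ is an $n\times n$ matrix each of whose rows is a permutation of $1,\ldots,n$. Here $d=n$ and $\tau=1$.

\begin{cor}
The number of singular row-Latin squares of order $n$ is
\[
\binom n2(n!)^{n-1}\Big(1+O(n^{-1+\varepsilon})\Big).
\]
\end{cor}

The case $a=(1,\ldots,n)$ also controls generic real vectors.

\begin{cor}\label{cor:generic}
For all $a\in\R^n$ outside a proper algebraic subset, and all $2\le p\le n$, the probability that $p$ independent uniform rearrangements of $a$ are dependent is $\binom p2(1+O(n^{-1+\varepsilon}))/n!$.
\end{cor}

\begin{proof}
If a tuple of permutations gives independent rows at $a=(1,\ldots,n)$, then some maximal minor is a nonzero polynomial in $a$. Outside the zero sets of these finitely many polynomials, the probability of dependence is at most its value at $(1,\ldots,n)$. The lower bound comes from two equal permutations.
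\end{proof}

Table \ref{tab} compares the result with earlier work.

\begin{table}[ht]
\centering
\caption{Singularity probability of $n\times n$ matrices with independent rows}\label{tab}
\smallskip
\begin{tabular}{|l|l|l|}
\hline
Distribution of a row & Probability & Reference\\
\hline
independent signs & $(2+o(1))n^22^{-n}$ & \citet{HSW}\\
independent, uniform on $\{-m,\ldots,m\}$ & at most $m^{-cn}$ & \citet{KL}\\
$n/2$ zeros and $n/2$ ones, permuted & $(1/2+o(1))^n$ & \citet{JSS}\\
non-degenerate vector, permuted & polynomial upper bound & \citet{DNPTV}\\
$(1,\ldots,n)$, permuted & $(1+o(1))\binom n2/n!$ & Theorem \ref{thm:main}\\
\hline
\end{tabular}
\end{table}

\section{Discussion}

The proof separates three sources of linear dependence.
\begin{itemize}
\item Equal or opposite pairs have probability $(1+o(1))\tau\binom p2/n!$.
\item Circuits with between $3$ and $n/\log^2n$ rows have probability at most $e^{-cn}/n!$.
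\item Longer circuits have probability $O(n^{1+\varepsilon}/n!)$, and can occur only when $p>n/\log^2n$.
\end{itemize}
We do not know the true order of the last term.

The question of \citet{DNPTV} was raised for general real vectors. We have answered it under \eqref{eq:a} and for the generic vectors of Corollary \ref{cor:generic}, but not for every vector. Condition \eqref{eq:a} is used to bound minors and to ensure that the entries are well spread modulo powers of one fixed prime. We expect Theorem \ref{thm:main} to hold for all vectors with distinct real entries. Since the argument is arithmetic, it also gives no useful estimate for the least singular value.

\section{Proof}

\subsection{Outline and proofs of the theorems}

For $v\in\Z^d$ and $k\ge0$, put
\[
h_k(v)=\ell^k\,\P\big(\ip{\bar X}{v}\equiv0 \bmod \ell^k\big).
\]
This depends only on $v$ modulo $\ell^k$, and it is unchanged when $v$ is multiplied by an integer prime to $\ell$. Clearly $h_0=1$ and $h_k\le\ell h_{k-1}$. For the normal vector of a rich subspace, $h_k$ eventually becomes large. We show that it stays bounded for small $k$, and that a later jump is very rare.

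Let $P=\ell^t$ be the least power of $\ell$ with $P\ge n^{6/5}$. Let $q_0$ be the least power of $\ell$ exceeding $2\Lambda n$, and let $m_0=\lfloor n^{9/10}\rfloor$. For $v\in\Z^d$ write $v^\circ=(v_1,\ldots,v_{n-1},0)\in\Z^n$. Then $\ip{\bar x}{v}-\ip{x}{v^\circ}$ equals $v_n$ if $d=n$, and equals $0$ otherwise.

Call $v$ \emph{admissible} if $v^\circ\not\equiv0\pmod\ell$. Call $v$ \emph{sparse modulo $Q$} if all but at most $m_0$ coordinates of $v^\circ$ are congruent to each other modulo $Q$.

\begin{lem}\label{lem:coarse}
(i) The probability that some admissible $v$, sparse modulo $q_0$, is orthogonal to all of $\bar X_1,\ldots,\bar X_d$ is at most $n^{-n}e^{o(n)}$.

(ii) If $v$ is admissible and not sparse modulo $q_0$, then $h_k(v)\le6\Lambda$ for $0\le k\le t$.
\end{lem}

Put $L=6\Lambda+2$. Let $k_*$ be the largest integer with $\ell^{k_*}\le N/n^{1+\varepsilon/2}$, and let
\[
\delta_k=(k_*-k+1)^{-2},\qquad t<k\le k_* .
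\]
Then $k_*\le n\log n$, $\delta_k\ge n^{-3}$ and $\sum_k\delta_k<2$. The next lemma is the main estimate.

\begin{lem}\label{lem:jump}
Fix $M>0$. For large $n$ and every $t<k\le k_*$, a uniform $u\in(\Z/\ell^k\Z)^d$ satisfies
\[
\P\big(h_{k-t}(u)\le L,\ \ h_k(u)-h_{k-1}(u)\ge\delta_k\big)\le e^{-Mn}\,\frac{\ell^k}{N}.
\]
\end{lem}

Its proof needs a description of the span of a few random rows. For an integer $B\ge1$, call a linearly independent tuple $y\in\Omega^j$ \emph{$B$-regular} if it has the following properties.
\begin{itemize}
\item[(R1)] There is $J_0\subset[j]$ with $|J_0|\le B$ such that every point of $\Omega\cap V(y)$ other than $\pm y_1,\ldots,\pm y_j$ lies in $\spn(y_i:i\in J_0)$.
\item[(R2)] $|\Omega\cap V(y)|\le2j+\sqrt n$.
\item[(R3)] $D(y)\le B^j$.
\end{itemize}
A property similar to (R1) appears in the study of dense relation spaces in \citet{HSW}.

\begin{lem}\label{lem:regular}
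For all $\omega,M'>0$ there is $B$ such that, for large $n$ and $1\le j\le\omega n/\log n$,
\[
\P\big((X_1,\ldots,X_j)\text{ is linearly independent but not $B$-regular}\big)\le e^{-M'n}.
\]
\end{lem}

We first deduce the theorems from Lemmas \ref{lem:coarse} and \ref{lem:jump}.

\begin{proof}[Proof of Theorem \ref{thm:rich}]
Suppose that $X_1,\ldots,X_d$ lie in a rich subspace $H$. The vectors $\bar x$ with $x\in\Omega\cap H$ span a proper rational subspace, so they are orthogonal to some $v\in\Z^d$ with coprime coordinates. This $v$ is admissible. Otherwise $d=n$ and $\ip{\bar x}{v}\equiv v_n\not\equiv0\pmod\ell$ for every $x$. By Lemma \ref{lem:coarse}(i), we may assume that $v$ is not sparse modulo $q_0$.

By Lemma \ref{lem:coarse}(ii), $h_k(v)\le6\Lambda$ for $k\le t$. On the other hand,
\[
h_{k_*}(v)\ge\ell^{k_*}n^{1+\varepsilon}/N\ge n^{\varepsilon/2}/\ell>L .
\]
As $\sum_k\delta_k<2$, there is a least $k\in(t,k_*]$ with $h_k(v)-h_{k-1}(v)\ge\delta_k$, and $h_i(v)\le L$ for all $i<k$. Put $q=\ell^k$. The residue of $v$ modulo $q$ belongs to
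\[
\mathcal B_k=\big\{u\in(\Z/q\Z)^d:\ h_{k-t}(u)\le L,\ \ h_k(u)-h_{k-1}(u)\ge\delta_k,\ \ h_k(u)\le\ell L\big\}.
\]
So do its multiples by units. These are distinct, and there are at least $q/2$ of them. All are orthogonal to $\bar X_1,\ldots,\bar X_d$ modulo $q$.

A fixed $u\in\mathcal B_k$ has this orthogonality property with probability $(h_k(u)/q)^d\le(\ell L/q)^d$. By Markov's inequality and Lemma \ref{lem:jump}, the contribution of level $k$ is at most
\[
\frac2q\,|\mathcal B_k|\Big(\frac{\ell L}{q}\Big)^d\le\frac{2(\ell L)^de^{-Mn}}{N}.
\]
Take $M=\log(\ell L)+2$. Since $1/N\le e^nn^{-n}$, the sum over at most $n\log n$ levels is at most $n^{-n}$. This proves \eqref{eq:rich}.

Finally, let $H=\spn(X_1,\ldots,X_{d-1})$. Splitting according to whether $H$ is rich gives
\[
\E|\Omega\cap H|=N\,\P(X_d\in H)\le n^{1+\varepsilon}+Nn^{-n}e^{o(n)}=n^{1+\varepsilon}+o(1).\qedhere
\]
\end{proof}

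\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\mu=\tau\binom p2/N$. The events $\{X_i=\pm X_j\}$ for $i<j$ are pairwise independent, and each has probability $\tau/N$. Their union therefore has probability between $\mu-\mu^2/2$ and $\mu$. It remains to show that a circuit of size at least three occurs with probability $O(n^{-1+\varepsilon}\mu)$. Let $c_0=\lfloor n/\log^2n\rfloor$.

For circuits of size $3\le c\le c_0$, use (C). There are at most $n^c$ choices of rows, $n^3$ choices of the prime, and $n^{3c}$ choices of coefficients. By Lemma \ref{lem:units}(ii), the total probability is at most
\[
n^{4c_0+4}\,0.9^{\,n-1}/N=0.9^{\,n}e^{o(n)}/N .
\]

A larger circuit can exist only if $p>c_0$. In that case more than $c_0$ rows each lie in the span of the other rows. Apply Markov's inequality, symmetry, and \eqref{eq:span} with $\varepsilon/2$ in place of $\varepsilon$. The probability is at most
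\[
\frac p{c_0}\,\P\big(X_p\in\spn(X_1,\ldots,X_{p-1})\big)
\le\frac p{c_0}\,\P\big(X_d\in\spn(X_1,\ldots,X_{d-1})\big)
\le\frac{2pn^{1+\varepsilon/2}}{c_0N}.
\]
The ratio of this bound to $\mu$ is $O(n^{1+\varepsilon/2}/c_0^2)=O(n^{-1+\varepsilon})$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:coarse}}

\textbf{Step 1. Sparse vectors.}
Let $v$ be admissible and sparse modulo $\ell^k$, with $k\ge1$. Write $v^\circ\equiv c(1,\ldots,1)+w\pmod{\ell^k}$, where $w$ is supported on a set $J$ of size at most $m_0$. The vector $v^\circ$ is nonzero modulo $\ell$ and has last coordinate zero, so it is not constant modulo $\ell$. Hence $w_i$ is a unit for some $i\in J$.

Modulo $\ell^k$, the form $\ip{\bar X}{v}$ is a constant plus $\sum_{i'\in J}w_{i'}X(i')$. Given the other entries indexed by $J$, the entry $X(i)$ is uniform on at least $n-m_0$ values. Therefore
\begin{equation}\label{eq:sparse}
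\P\big(\ip{\bar X}{v}\equiv0\bmod\ell^k\big)\le\frac{\nu_k}{n-m_0},
\end{equation}
where $\nu_k$ is the largest number of elements of $A$ in one residue class modulo $\ell^k$. Note that $\nu_k\le2\Lambda n/\ell^k+1$, and that $\nu_k=1$ when $\ell^k=q_0$.

There are at most $\binom n{m_0}q_0^{m_0+2}=e^{o(n)}$ sparse residues modulo $q_0$. Since $(n-m_0)^{-d}=n^{-n}e^{o(n)}$, a union bound proves (i).

\medskip\noindent\textbf{Step 2. The remaining vectors.}
Let $v$ be as in (ii). Let $j\ge0$ be the largest integer such that $v$ is sparse modulo $\ell^j$. Then $\ell^j\le2\Lambda n$. For $1\le k\le j$, \eqref{eq:sparse} gives $h_k(v)\le4\Lambda n/(n-m_0)\le5\Lambda$, and this bound also holds for $k=0$. For $j<k\le t$, Fourier inversion gives
\begin{equation}\label{eq:diff}
h_k(v)-h_j(v)=\sum_\alpha\E\,e\big(\alpha\ip{\bar X}{v}\big),
\end{equation}
where $\alpha$ runs over the elements of $\ell^{-k}\Z/\Z$ of order at least $\ell^{j+1}$.

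Take a maximal family of disjoint pairs $\{i,i'\}$ with $v^\circ_i\not\equiv v^\circ_{i'}\pmod{\ell^{j+1}}$. The uncovered coordinates are all congruent, so more than $m_0$ coordinates are covered. Keep $m_1=\lfloor m_0/2\rfloor$ of the pairs. Swapping the entries within any of these pairs preserves the law of $X$. Averaging over all such swaps, a standard device for permutation sums \citep[see][]{Tran,DNPTV}, gives
\begin{equation}\label{eq:cos}
\big|\E\,e(\alpha\ip{\bar X}{v})\big|\le\E\prod_{\{i,i'\}}\big|\cos\big(\pi\beta_{ii'}(X(i)-X(i'))\big)\big|,
\qquad\beta_{ii'}=\alpha(v_i^\circ-v_{i'}^\circ).
\end{equation}

Each $\beta=\beta_{ii'}$ has order $\ell^g$ in $\R/\Z$ for some $1\le g\le t$. Put $\eta=n/(8P)$. For a fixed integer $b$, the condition $\|\beta(b-b')\|\le\eta$ confines the integer $b'$ to at most $2\eta\ell^g+1$ classes modulo $\ell^g$. The number of such $b'\in A$ is thus at most
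\[
(2\eta\ell^g+1)\Big(\frac{2\Lambda n}{\ell^g}+1\Big)\le4\Lambda\eta n+\frac n4+\frac n8+1\le\frac n2 .
\]

Reveal the pairs one at a time. Given the earlier pairs and $X(i)$, the entry $X(i')$ is uniform on at least $n-m_0$ values. So $\|\beta(X(i)-X(i'))\|>\eta$ with conditional probability at least $1/4$. Since $|\cos\pi z|\le1-4\|z\|^2$, the right side of \eqref{eq:cos} is at most $(1-\eta^2)^{m_1}\le\exp(-c\sqrt n)$, where $c>0$ depends only on $\ell$. The sum \eqref{eq:diff} has at most $P$ terms, so it is $o(1)$. This proves (ii). \qed

\subsection{Proof of Lemma \ref{lem:jump}}

Put $q=\ell^k$ and $\kappa=N/q$, so that
\begin{equation}\label{eq:kappa}
n^{1+\varepsilon/2}\ell^{k_*-k}\le\kappa\le N .
\end{equation}
Choose
\[
\omega=\frac{10(M+1)}{\varepsilon},\qquad M'=9\omega+M+1,\qquad r=2\Big\lfloor\frac{\omega n}{2\log n}\Big\rfloor ,
\]
and let $B$ be given by Lemma \ref{lem:regular}. Then $n^r=e^{\omega n+o(n)}$, and $C^r=e^{o(n)}$ for every fixed $C>0$. We use $P\le n^2$ and $L\le n$ without comment.

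\medskip\noindent\textbf{Step 1. A conditional moment.}
Write $u=u_0+(q/P)w$, where $u_0$ and $w$ are independent and uniform on $\{0,\ldots,q/P-1\}^d$ and $(\Z/P\Z)^d$ respectively. Let
\[
S=\{x\in\Omega:\ip{\bar x}{u_0}\equiv0\bmod q/P\}.
\]
Then $|S|=\kappa P\,h_{k-t}(u)$. So the condition $h_{k-t}(u)\le L$ says that $|S|\le L\kappa P$, and it depends only on $u_0$.

For $x\in S$ put $c_x=\ip{\bar x}{u_0}P/q\in\Z$. We have
\begin{align*}
h_k(u)&=\kappa^{-1}\,\#\{x\in S:c_x+\ip{\bar x}{w}\equiv0\bmod P\},\\
h_{k-1}(u)&=(\kappa\ell)^{-1}\,\#\{x\in S:c_x+\ip{\bar x}{w}\equiv0\bmod P/\ell\}.
\end{align*}
Expand both indicators in characters modulo $P$. The frequencies divisible by $\ell$ cancel in the difference. With $U$ the set of units modulo $P$, this leaves
\[
\Delta:=h_k(u)-h_{k-1}(u)=\frac1{\kappa P}\sum_{x\in S}\sum_{\theta\in U}e\Big(\frac{\theta(c_x+\ip{\bar x}{w})}{P}\Big).
\]
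For $x=(x_1,\ldots,x_r)\in\Omega^r$ define
\[
\Theta(x)=\#\Big\{\theta\in U^r:\sum_i\theta_i\bar x_i\equiv0\bmod P\Big\}.
\]
Averaging over $w$ gives $\E(\Delta^r\mid u_0)\le(\kappa P)^{-r}\sum_{x\in S^r}\Theta(x)$. Since $\Delta$ is real and $r$ is even, the probability in the lemma is at most $\delta_k^{-r}T$, where
\[
T=(\kappa P)^{-r}\,\E\Big[\mathbf 1\{|S|\le L\kappa P\}\sum_{x\in S^r}\Theta(x)\Big].
\]

\medskip\noindent\textbf{Step 2. Reduction to independent tuples.}
From each $x\in S^r$ select a basis $y=(y_1,\ldots,y_j)$ of its span. The other $r-j$ vectors form a tuple $z$ with entries in $S\cap V(y)$. The function $\Theta$ is symmetric in its arguments. Put
\[
W(y)=\max_{S'}\sum_{z\in(S'\cap V(y))^{r-j}}\Theta(y,z),\qquad
F(y)=\frac{D(y)W(y)}{(\kappa P)^{r-j}},
\]
where the maximum is over $S'\subset\Omega$ with $|S'|\le L\kappa P$. Set $F(y)=0$ when $y$ is dependent.

By \eqref{eq:smith2}, all entries of an independent $y$ belong to $S$ with probability at most $D(y)(P/q)^j=D(y)(\kappa P/N)^j$. Summing over $y$ and over the positions of the basis, we obtain
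\begin{equation}\label{eq:T}
T\le\sum_{j=1}^r\binom rj\,\E F(X_1,\ldots,X_j)\le2^r\max_{1\le j\le r}\E F(X_1,\ldots,X_j).
\end{equation}
Besides the trivial bound $\Theta(y,z)\le P^r$, we have $\Theta(y,z)\le P^{r-j}D(y)$. This follows from \eqref{eq:smith1} after fixing the coefficients of $z$.

\medskip\noindent\textbf{Step 3. Three types of independent tuples.}

\emph{Type 1: $j<r$ and $y$ is not $B$-regular.}
By \eqref{eq:odl}, the first entry of $z$ has at most $n^j$ choices. Each other entry has at most $L\kappa P$ choices. Hence
\[
F(y)\le n^{2r}P^rn^rL^r/(\kappa P)\le n^{6r}/\kappa .
\]
By Lemma \ref{lem:regular}, these tuples contribute at most $n^{6r}e^{-M'n}/\kappa$ to $\E F$.

\emph{Type 2: $j\le3r/4$ and $y$ is $B$-regular.}
By (R2), each entry of $z$ has at most $2j+\sqrt n\le n$ choices. Using (R3) and $n<\kappa$,
\[
F(y)\le D(y)^2(n/\kappa)^{r-j}\le B^{2r}(n/\kappa)^{r/4}.
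\]

\emph{Type 3: either $j=r$, or $3r/4<j<r$ and $y$ is $B$-regular.}
Here $F(y)\le n^{2r}P^rL^r\le n^{5r}$. We show that $F(y)>0$ is unlikely.

Suppose that $\Theta(y,z)>0$ for some $z$ with entries in $\Omega\cap V(y)$. If $j=r$, let $J=[r]$. Otherwise obtain $J$ from $[j]$ by removing the set $J_0$ of (R1), and every $i$ such that $y_i$ or $-y_i$ occurs in $z$. In both cases
\[
|J|\ge j-(r-j)-B\ge r/3 .
\]
All entries of $z$ lie in $\spn(y_i:i\notin J)$. So for some $\theta\in U^J$, the vector $\sum_{i\in J}\theta_i\bar y_i$ is congruent modulo $P$ to an element of the lattice
\[
\Gamma=\Z^d\cap\spn(\bar y_i:i\notin J).
\]
This lattice has rank at most $r$, so it has at most $P^r$ residues modulo $P$.

Now take $y_i=X_i$, fix $J$ and $\theta$, and condition on the rows outside $J$. These rows determine $\Gamma$. Apply Lemma \ref{lem:units}(i) with $Q=P$ and $s=\lfloor n^{1/6}\rfloor$, which is allowed because $2s\le r/3$ and $2\Lambda sn<P$. A union bound over $J$, $\theta$ and the residue shows that a tuple of Type 3 with $F>0$ occurs with probability at most
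\[
2^rP^{2r}(2/\sqrt s)^{n-1}/N\le n^{5r-n/13}/N .
\]
Since $\kappa\le N$, Type 3 contributes at most $n^{10r-n/13}/\kappa$ to $\E F$.

\medskip\noindent\textbf{Step 4. Conclusion.}
Combining \eqref{eq:T} with Step 3 and $\delta_k\ge n^{-3}$ gives
\[
\kappa\,\delta_k^{-r}T\le2^r\Big[n^{9r}e^{-M'n}+n^{13r-n/13}+B^{2r}\delta_k^{-r}\kappa(n/\kappa)^{r/4}\Big].
\]
The first two terms in the bracket are at most $e^{-(M+1)n+o(n)}$. For the third, put $i=k_*-k$. We have $\kappa(n/\kappa)^{r/4}\le n(n/\kappa)^{r/5}$ once $r\ge20$. So \eqref{eq:kappa} bounds the third term by
\[
nB^{2r}\big((i+1)^2\ell^{-i/5}\big)^rn^{-\varepsilon r/10}\le e^{-\varepsilon\omega n/10+o(n)}=e^{-(M+1)n+o(n)},
\]
where we used $\sup_{i\ge0}(i+1)^2\ell^{-i/5}<\infty$. Thus $\delta_k^{-r}T\le e^{-Mn}/\kappa$ for large $n$, uniformly in $k$. \qed

\subsection{Proof of Lemma \ref{lem:regular}}

Let $s\ge2$ and $g\ge3$ be integers, let $R$ be a power of $\ell$, and put $B=\max(2sg,R)$. These constants are chosen below in terms of $\omega$, $M'$ and $\Lambda$. All events in this proof include the condition that $y=(X_1,\ldots,X_j)$ is linearly independent.

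The \emph{support} of $z=\sum_iw_iX_i\in\Omega$ is $\{i:w_i\ne0\}$. It has one element exactly when $z=\pm X_i$ for some $i$. Call $z\in\Omega\cap V(y)$ \emph{new} if its support has at least two elements. A point together with the rows in its support forms a circuit.

\medskip\noindent\textbf{Step 1. No point has a large support.}
Suppose that some $z\in\Omega\cap V(y)$ has support of size at least $2s$. By (C), there is a relation $\theta_0z+\sum_i\theta_iX_i\equiv0$ modulo a prime $Q\in[n^2,n^3]$, with at least $2s$ nonzero coefficients.

For fixed $Q$ and $\theta$, the expected number of $z\in\Omega$ satisfying this congruence is $N$ times the probability that $X_0$ satisfies it. By Lemma \ref{lem:units}(i), this is at most $(2/\sqrt s)^{n-1}$. So the event has probability at most
\[
n^{3j+6}(2/\sqrt s)^{n-1}\le e^{3\omega n+o(n)}(2/\sqrt s)^{n}.
\]
Choose $s$ so that this is at most $e^{-(M'+1)n}$ for large $n$.

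\medskip\noindent\textbf{Step 2. Property (R1).}
Suppose that all supports have size less than $2s$, but that the supports of the new points cover more than $B$ indices. Take a minimal family of new points whose supports have the same union. It has at least $g$ members. By minimality, the support of each member contains an index that lies in no other member's support. Keep $g$ members.

By Section 2, the coefficients of each member are ratios of integers bounded by $n^{4s}$. So there are only $n^{O(1)}$ choices for all the supports and coefficients, with an exponent depending on $s$ and $g$. By Lemma \ref{lem:private}, the event has probability at most $n^{O(1)}(3/g)^{n-g}$. Choose $g$ so that this is at most $e^{-(M'+1)n}$ for large $n$. Outside the events of Steps 1 and 2, (R1) holds.

\medskip\noindent\textbf{Step 3. Property (R3).}
If no invariant factor is divisible by $R$, then $D(y)\le R^j\le B^j$. Otherwise there is $\theta\in\Z^j$, nonzero modulo $\ell$, with $\sum_i\theta_iX_i\equiv0\pmod R$. Given $\theta$, the residue of one row modulo $R$ is then determined by the other rows.

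A residue class in $(\Z/R\Z)^n$ contains at most $(2\Lambda n/R+1)^n$ points of $\Omega$. As $N\ge(n/e)^n$, the event has probability at most
\[
R^j(3e\Lambda/R)^n=e^{o(n)}(3e\Lambda/R)^n .
\]
Choose $R$ so that this is at most $e^{-(M'+1)n}$ for large $n$. The constant $B$ is now fixed.

\medskip\noindent\textbf{Step 4. Property (R2).}
Suppose that (R1) holds and (R2) fails. Then $V_0=\spn(X_i:i\in J_0)$ has dimension $b\le B$ and contains more than $\sqrt n$ points of $\Omega$. In the $b\times n$ matrix with these rows, choose $b$ columns with the largest absolute determinant. By Cramer's rule, every column is a combination of them with coefficients in $[-1,1]$. So for $z\in V_0$, the norm $\|z\|_\infty$ is at most $b$ times the largest absolute value of the chosen coordinates of $z$.

Divide $[-\Lambda n,\Lambda n]^b$ into $\lfloor n^{1/(2B)}\rfloor^b\le\sqrt n$ equal cubes. Two points of $\Omega\cap V_0$ have their chosen coordinates in the same cube. Their difference is a nonzero vector $z\in\Z^n\cap V_0$ with $\|z\|_\infty\le n^{1-1/(3B)}$.

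Write $z=\sum_{i\in J_0}w_iX_i$. By Cramer's rule, there are only $n^{O(1)}$ choices for $J_0$ and $w$. Given $J_0$, $w$ and $z$, the equation determines one row from the others, so it holds with probability at most $1/N$. The event therefore has probability at most
\[
n^{O(1)}\big(3n^{1-1/(3B)}\big)^n/N\le n^{O(1)}(3e)^nn^{-n/(3B)}\le e^{-(M'+1)n}.
\]
Adding the four bounds proves the lemma. \qed

\appendix
\section{Auxiliary lemmas}

Both lemmas are proved by revealing a matrix with independent rows in $\Omega$ one column at a time. When $m$ columns remain, the entries of the next column are conditionally independent, and each is uniform on an $m$-element subset of $A$.

\begin{lem}\label{lem:units}
Let $Q$ be a positive integer, let $\theta_1,\ldots,\theta_j\in\Z$ and $c\in\Z^n$, and put $\Pi=\P(\sum_i\theta_iX_i\equiv c\bmod Q)$.

(i) If $s\ge2$, $Q>2\Lambda sn$, and at least $2s$ of the $\theta_i$ are prime to $Q$, then $\Pi\le(2/\sqrt s)^{n-1}/N$.

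(ii) If $Q>4\Lambda n$ and at least three of the $\theta_i$ are prime to $Q$, then $\Pi\le0.9^{\,n-1}/N$.
\end{lem}

\begin{proof}
Conditioning on the other rows, we may assume that all $\theta_i$ are prime to $Q$, with $j=2s$ in (i) and $j=3$ in (ii). Consider the stage at which $m\ge2$ columns remain. Let $\xi_1,\ldots,\xi_j$ be the next entries, and let $f_i(b)=\E\,e(b\xi_i/Q)$, conditionally on the past. Multiplication by $\theta_i$ permutes $\Z/Q\Z$. By Fourier inversion and H\"older's inequality, the conditional probability that this column satisfies the congruence is at most
\[
\frac1Q\sum_{b\bmod Q}\prod_{i=1}^j|f_i(\theta_ib)|\le\max_i\frac1Q\sum_{b\bmod Q}|f_i(b)|^j .
\]

For an integer $s'\ge1$, the quantity $Q^{-1}\sum_b|f_i(b)|^{2s'}$ is the probability that two independent sums of $s'$ copies of $\xi_i$ are congruent modulo $Q$. If $Q>2\Lambda s'n$, congruence is the same as equality. In case (i), \eqref{eq:LO} therefore gives the bound $2/(m\sqrt s)$.

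In case (ii), the second moment equals $1/m$. By \eqref{eq:LO}, the fourth moment is at most $\sqrt{2/\pi}/m\le0.8/m$. By the Cauchy--Schwarz inequality, the third moment is at most $0.9/m$. Multiplying over $m=2,\ldots,n$ proves both statements.
\end{proof}

\begin{lem}\label{lem:private}
Let $3\le g\le n$, and let $(w_{li})$ be a real $g\times j$ matrix in which every row has at least two nonzero entries. Suppose that for each $l$ there is a column $i_l$ whose only nonzero entry is $w_{li_l}$. Then
\[
\P\Big(\sum_iw_{li}X_i\in\Omega\text{ for all }l\in[g]\Big)\le(3/g)^{n-g}.
\]
\end{lem}

\begin{proof}
We first prove a bound of the type studied by \citet{Pol}. Let $b_1<\cdots<b_m$ and $c_1<\cdots<c_m$ be real numbers, and let $\mathcal R(\zeta)$ count the pairs $(\alpha,\beta)$ with $c_\beta-b_\alpha=\zeta$. List the pairs for each $\zeta$ in increasing order, and give the $i$th pair the weight $i^g-(i-1)^g$. The weights for $\zeta$ add up to $\mathcal R(\zeta)^g$. Both indices increase along the list, so the $i$th pair has $\min(\alpha,\beta)\ge i$. The weight is increasing in $i$, and exactly $2(m-i)+1$ pairs have $\min(\alpha,\beta)=i$. Hence
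\begin{equation}\label{eq:rep}
\sum_\zeta\mathcal R(\zeta)^g\le\sum_{i=1}^m\big(2(m-i)+1\big)\big(i^g-(i-1)^g\big)
=m^g+2\sum_{i<m}i^g\le m^g\Big(1+\frac{2m}{g+1}\Big).
\end{equation}

Now let $Z_1,\ldots,Z_g$ be further independent uniform elements of $\Omega$. The probability in the lemma equals
\[
N^g\,\P\Big(Z_l=\sum_iw_{li}X_i\text{ for all }l\Big).
\]
Consider the stage at which $m$ columns remain, and denote the next entries of $X_i$ and $Z_l$ by $\xi_i$ and $\xi'_l$. Equation $l$ reads
\[
\xi'_l-w_{li_l}\xi_{i_l}=\zeta_l,\qquad\text{where }\ \zeta_l=\sum_{i\ne i_l}w_{li}\xi_i .
\]
The variable $\zeta_l$ involves none of $\xi_{i_1},\ldots,\xi_{i_g}$, and its atoms are at most $1/m$.

Given $\zeta_1,\ldots,\zeta_g$, the $g$ equations are independent. Equation $l$ holds with probability $\mathcal R_l(\zeta_l)/m^2$, where $\mathcal R_l\le m$ is a representation function as above. By H\"older's inequality and \eqref{eq:rep}, the conditional probability that the column satisfies all the equations is
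\[
m^{-g}\,\E\prod_l\frac{\mathcal R_l(\zeta_l)}m
\le m^{-g}\max_l\frac1m\sum_\zeta\Big(\frac{\mathcal R_l(\zeta)}m\Big)^g
\le m^{-g}\Big(\frac1m+\frac2{g+1}\Big).
\]
For $m\ge g$ this is at most $(3/g)m^{-g}$. For $m<g$ we use the bound $m^{-g}$, which follows from $\mathcal R_l\le m$. Multiplying over $m=1,\ldots,n$ and then by $N^g$ completes the proof.
\end{proof}

\end{document}
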